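\documentclass[11pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,indentfirst}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\overline\Omega}
\newcommand{\dO}{\partial\Omega}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{\bfseries\Large Monotonicity of second Neumann eigenfunctions on
centrally symmetric convex domains in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
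\maketitle

\begin{abstract}
We prove that on a bounded, centrally symmetric, convex planar domain,
each second Neumann eigenfunction is strictly increasing in some
direction. This settles the planar case of a conjecture of Jerison and
Nadirashvili, who treated domains with two axes of symmetry. The boundary
need not be smooth and the eigenvalue need not be simple. Unless the domain
is a rectangle, there is exactly one hot spot and exactly one cold spot.
The main difficulty is to control critical points on the boundary, which
the recent solution of the hot spots conjecture leaves unrestricted.
Given a superfluous boundary critical point, we multiply the boundary values
of the gradient by the indicator function of an antipodal pair of arcs and
extend the product along nodal domains. The resulting comparison field
violates the variational principle for the divergence--curl energy.
\end{abstract}

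\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{intro}

Let $\Omega\subset\R^2$ be a bounded convex domain with outward unit normal
$n$. We study real solutions of
\begin{equation}\label{neumann}
 \begin{cases}
 -\Delta u=\mu u&\text{in }\Omega,\\
 \partial_nu=0&\text{on }\dO,
 \end{cases}
\end{equation}
by which we mean functions $u\in H^1(\Omega)$ with
$\int_\Omega\nabla u\cdot\nabla\varphi=\mu\int_\Omega u\varphi$ for all
$\varphi\in H^1(\Omega)$. The eigenvalues form a sequence
$0=\mu_1<\mu_2\le\mu_3\le\cdots$. From now on $\mu=\mu_2$, and $\lambda_D$
is the lowest Dirichlet eigenvalue of $\Omega$. We call $\Omega$
\emph{symmetric} if $-\Omega=\Omega$.

The hot spots conjecture of Rauch, in the form given in \cite{BB}, predicts
that the extrema of a second Neumann eigenfunction lie on the boundary.
It fails for some planar domains with holes \cite{BW} and for convex domains
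of high dimension \cite{DP}. Most of the early positive results establish
the stronger fact that the eigenfunction is monotone. Monotonicity in a fixed
direction is known for lip domains \cite{AB,BB,Roh} and for triangles
\cite{CGY}; see also \cite{DGJ,JM,Pascu} for related results. Jerison and
Nadirashvili \cite{JN} obtained it for convex planar domains with two axes of
symmetry. They conjectured that central symmetry is enough:
\begin{quote}
\emph{On a symmetric convex domain, every second Neumann eigenfunction is
monotone in some direction.}
\end{quote}
See \cite[Section 8]{JN}, and see \cite{Jer} for Jerison's related program of
showing that the level sets are Lipschitz graphs.

The hot spots conjecture itself has now been proved for simply connected
planar domains. OpenAI \cite{OAI} showed that a second eigenfunction on a
smooth domain of this type has no interior critical point. Deng, Jiang, Yang
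and Zou \cite{DJYZ} gave a different proof, valid for Lipschitz domains and
also in curved space forms. Further nonsmooth versions appear in
\cite{Ban,Li}, and the maximum modulus on convex domains is treated in
\cite{DJY}. These theorems do not give monotonicity, and they do not limit the
number of hot spots. Indeed, Miyamoto \cite{Miy} constructed convex planar
domains with arbitrarily many isolated hot spots on the boundary.

Our main result proves the conjecture of Jerison and Nadirashvili in the
plane and identifies the direction.

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be a bounded symmetric convex domain, and let $u$ be
any second Neumann eigenfunction of $\Omega$.
\begin{enumerate}
\item[\rm(i)] There is a unit vector $e$ such that
\begin{equation}\label{monotone}
 e\cdot\nabla u(x)>0\qquad\text{for every }x\in\Omega.
\end{equation}
\item[\rm(ii)] If $\Omega$ is not a rectangle, then $u$ attains its maximum
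over $\cO$ at a single point $a\in\dO$, and its minimum only at $-a$. It is
monotone along each of the two boundary arcs joining $a$ to $-a$, and
\eqref{monotone} holds for the outward unit normal $e$ of any supporting
line at $a$.
\item[\rm(iii)] If $\dO$ is smooth and has positive curvature, then $a$ and
$-a$ are the only zeros of $\nabla u$ in $\cO$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{levels}
Let $\Omega$ and $u$ be as in Theorem~\ref{main}. For a suitable $e$ and
every $t$ with $|t|<\max u$, the level set $\{x\in\Omega:u(x)=t\}$ is the
graph of a real-analytic function over an open interval of the line
$e^\perp$. If $\Omega$ is strictly convex, this function is Lipschitz.
\end{corollary}

The Lipschitz constant that we obtain depends on $\Omega$, $u$ and $t$. We
make no claim about a universal constant, or about higher dimensions.

\vspace{1em}
{\noindent\bf Idea of the proof:}
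The field $W=\nabla u$ is tangent to $\dO$, and among tangent fields it
minimizes the quotient
\[
 \int_\Omega\bigl((\diver Y)^2+(\curl Y)^2\bigr)\Big/\int_\Omega|Y|^2 .
\]
On a symmetric domain $W$ is even. Write $W=f\tau$ on $\dO$, where $\tau$ is
the unit tangent. Suppose first that $\dO$ is smooth with positive curvature.
If $f$ changes sign only at two antipodal points $\pm a$, then
$n(a)\cdot W\ge0$ on $\dO$, and the maximum principle gives \eqref{monotone}.
So it is enough to show that $f$ has exactly two zeros, both simple. This is
true on the disk and is stable under perturbation. We deform $\Omega$ to the
disk, and must then exclude two events: a zero at $\pm a$ degenerates, or a
new zero appears at some point $p$. The first is excluded by a topological
argument in the quotient $\cO/\{\pm1\}$.

The key step excludes the second. Since $W$ vanishes at $a$ and $p$, we may
multiply its boundary values by the indicator function of the arc between
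these points and of the antipodal arc. To extend the product to $\Omega$, we
write $W$ in the constant frame $\tau(p),n(p)$. Each of the two components has
a union of nodal domains that reaches the boundary exactly along the chosen
arcs. For $\tau(p)\cdot W$ this is so because the curvature of $\dO$ forces a
saddle at $p$. Restricting each component to its nodal domains gives an even
tangent field with the same quotient as $W$. This field is a minimizer that
does not solve the Euler--Lagrange equation, which is impossible.

To reach general convex domains we approximate. When $\mu$ is double, a given
eigenfunction need not be a limit of eigenfunctions of the approximating
domains. We therefore prove the smooth result for a larger class of energies,
containing a matrix coefficient, and use this coefficient to select the
eigenfunction we want.

\vspace{1em}
{\noindent\bf Comparison with previous work:}
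The scheme of our key step comes from \cite{DJYZ}, and in a different form
from \cite{OAI}. There, an interior zero of the gradient is ruled out by
multiplying the boundary values of the gradient by real functions and showing
that the resulting fields have too little divergence--curl energy. We apply
this scheme to zeros on the boundary. The multipliers $\cos\theta$ and
$\sin\theta$ of \cite{DJYZ} are replaced by an indicator function, and their
inequality on the disk by a nodal decomposition. The variational principle for
the gradient is due to Rohleder \cite{Roh}, who used it on lip domains by
taking absolute values of the two components. Our decomposition is related to
that device and to Courant's nodal domain argument. The deformation of the
domain follows \cite{JN}. There the axes of symmetry supply the direction $e$
in advance, whereas here $e$ moves with the domain.

\vspace{1em}
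Section~\ref{prelim} recalls the variational principle and proves two
elementary lemmas. Section~\ref{smooth} contains the theorem on boundary
zeros for smooth domains. Section~\ref{proofmain} passes to arbitrary
symmetric convex domains and proves Theorem~\ref{main} and
Corollary~\ref{levels}.

\section{Preliminaries and auxiliary lemmas}\label{prelim}

In this section $\Omega$ is a bounded symmetric convex domain. Let $J$ be the
counterclockwise rotation by $\pi/2$, let $\tau=Jn$, and write
$p\times q=p_1q_2-p_2q_1$. Boundary arcs are traversed counterclockwise.
A function or field $Y$ is \emph{even} if $Y(-x)=Y(x)$. The symbol
$\|\cdot\|$ denotes the $L^2$ norm over the domain under discussion, and
$\mathcal S$ is the Neumann eigenspace of $\mu$.

We use three known facts. First, $\mu<\lambda_D$ \cite{Fil}. Second, on a
convex domain the solution of the Neumann problem with right-hand side in
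$L^2$ belongs to $H^2$ \cite[Theorem 3.2.1.3]{Gri}. Thus each
$u\in\mathcal S$ lies in $H^2(\Omega)\subset C(\cO)$, and it is analytic in
$\Omega$. The trace of $\nabla u$ has the form $f\tau$, and $u|_{\dO}$ is
absolutely continuous with arclength derivative $f$. Third, a nonzero
$u\in\mathcal S$ has no critical point in $\Omega$ \cite[Theorem 1.1]{DJYZ}.
The map $u\mapsto\nabla u(0)$ is therefore injective on $\mathcal S$. Since
the even part of an element of $\mathcal S$ lies in its kernel, we recover the
known conclusions
\begin{equation}\label{odd}
 \dim\mathcal S\le2,\qquad u(-x)=-u(x)\quad\text{for all }u\in\mathcal S.
\end{equation}
In particular, $\nabla u$ is even.

\subsection{The variational principle for the gradient}

Define
\[
 X(\Omega)=\{Y\in H^1(\Omega;\R^2):Y\cdot n=0\text{ on }\dO\},\qquad
 \E(Y)=\int_\Omega\bigl((\diver Y)^2+(\curl Y)^2\bigr).
\]
The next lemma is \cite[Lemma 2.2]{DJYZ} applied to $JY$; see also
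\cite{Roh}.

\begin{lemma}\label{hodge}
Every $Y\in X(\Omega)$ satisfies $\E(Y)\ge\mu\|Y\|^2$. Equality holds if and
only if $Y=\nabla u$ with $u\in\mathcal S$.
\end{lemma}

Suppose that $\dO$ is smooth, with curvature $\kappa\ge0$ and arclength $s$,
so that $\partial_sn=\kappa\tau$ and $\partial_s\tau=-\kappa n$. The integrand
of $\E$ equals $|\nabla Y|^2+2\det\nabla Y$. If $Y=f\tau$ on $\dO$, then
$2\int_\Omega\det\nabla Y=\int_{\dO}Y\times\partial_sY=\int_{\dO}\kappa f^2$.
Hence
\begin{equation}\label{gaffney}
 \E(Y)=\int_\Omega|\nabla Y|^2+\int_{\dO}\kappa|Y|^2
 \qquad\text{for }Y\in X(\Omega).
\end{equation}

\subsection{Rectangles and crossing paths}

\begin{lemma}\label{rect}
If a nonzero $u\in\mathcal S$ has an identically vanishing directional
derivative, then $\Omega$ is a rectangle.
\end{lemma}

\begin{proof}
In suitable coordinates $u=h(x_1)$, where $h''=-\mu h$ and $h\not\equiv0$.
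The boundary condition says that $h'(x_1)n_1=0$ almost everywhere on $\dO$.
So almost every boundary point either has $n_1=0$ or lies on one of finitely
many vertical lines. A vertical line meets $\dO$ in a segment or in at most
two points. Thus $n$ is parallel to a coordinate axis almost everywhere, and
the convex domain $\Omega$ is a rectangle.
\end{proof}

The following lemma is the place where central symmetry acts.

\begin{lemma}\label{cross}
Let $p_1,p_2,p_3,p_4$ be distinct points, met in this order on an arc of $\dO$
that contains no pair of antipodal points. Let $\gamma$ be a path in $\cO$
from $\pm p_1$ to $\pm p_3$, and $\gamma'$ a path in $\cO$ from $\pm p_2$ to
$\pm p_4$, with any choice of signs. Then $\gamma$ meets
$\gamma'\cup(-\gamma')$.
\end{lemma}

\begin{proof}
Map $\cO$ onto the closed unit disk by a radial homeomorphism, and follow this
by $z\mapsto z^2$. Two points have the same image only if they are equal or
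antipodal. The given arc is mapped injectively into the unit circle, so the
images of the two paths have interlacing endpoints. Two such paths in a closed
disk intersect.
\end{proof}

\section{The boundary zeros of ground states on smooth domains}\label{smooth}

We call $(\Omega,A)$ an \emph{admissible pair} if the following hold:
\begin{itemize}
\item $\Omega$ is a bounded symmetric convex domain with $C^\infty$ boundary
and $\kappa>0$;
\item $A$ is a smooth even field of positive definite symmetric matrices on
$\cO$, equal to the identity $I$ near $\dO$.
\end{itemize}
For $Y,Z\in X(\Omega)$ put
\begin{equation}\label{EA}
 \E_A(Y,Z)=\sum_{k=1}^2\int_\Omega A\nabla Y_k\cdot\nabla Z_k
 +\int_{\dO}\kappa\,Y\cdot Z,\qquad \E_A(Y)=\E_A(Y,Y).
\end{equation}
This form does not depend on the choice of Cartesian coordinates, and
$\E_I=\E$ by \eqref{gaffney}. Let $\lambda>0$ be the minimum of
$\E_A(Y)/\|Y\|^2$ over nonzero even $Y\in X(\Omega)$. We call the minimizers
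\emph{ground states}. Together with $0$ they form a finite-dimensional vector
space.

Even and odd fields are orthogonal both in $L^2$ and for $\E_A$. So a ground
state $W$ satisfies
\begin{equation}\label{EL}
 \E_A(W,Y)=\lambda\int_\Omega W\cdot Y\qquad\text{for all }Y\in X(\Omega).
\end{equation}
Near $\dO$ this is the absolute boundary problem for the Hodge Laplacian,
which is a regular elliptic problem \cite[Chapter 5, Section 9]{Tay}. Hence
$W\in C^\infty(\cO)$. With $f=W\cdot\tau$, equation \eqref{EL} becomes
\begin{equation}\label{system}
 -\diver(A\nabla W_k)=\lambda W_k\ \text{ in }\Omega,\qquad
 W=f\tau\quad\text{and}\quad\tau\cdot\partial_nW=-\kappa f\ \text{ on }\dO.
\end{equation}
Since $W$ is even and $\tau$ is odd, $f$ is odd.

\begin{theorem}\label{two}
For every ground state of an admissible pair, $f$ has exactly two zeros on
$\dO$. They are antipodal and simple.
\end{theorem}

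\subsection{The maximum principle and double zeros}

\begin{lemma}\label{maxp}
Let $W$ be a ground state, $\xi\in\R^2$ and $v=\xi\cdot W$. Every connected
component of $\{x\in\cO:v(x)>0\}$ meets $\dO$.
\end{lemma}

\begin{proof}
Let $\psi>0$ be the first Dirichlet eigenfunction of $-\diver(A\nabla)$, with
eigenvalue $\lambda'$. It is even, so $(\psi,0)$ is an even element of
$X(\Omega)$ with quotient $\lambda'$. This field is not a ground state, since
\eqref{system} would give $\tau_1\partial_n\psi=0$ on $\dO$, contrary to
Hopf's lemma. Thus $\lambda<\lambda'$.

If a component $D$ missed $\dO$, then $\varphi=\one_Dv$ would be a nonzero
Lipschitz function vanishing on $\dO$. Testing the equation for $v$ with
$\varphi$ gives $\int A\nabla\varphi\cdot\nabla\varphi=\lambda\int\varphi^2$,
which contradicts $\lambda<\lambda'$.
\end{proof}

These components are relatively open in $\cO$, and therefore path connected.
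The next lemma describes the saddle that the curvature creates at a double
zero of $f$.

\begin{lemma}\label{saddle}
Let $W$ be a ground state and let $f(p)=0$. Then $\partial_nW(p)=c\,n(p)$ for
some $c\in\R$. If also $\partial_sf(p)=0$, then $v=\tau(p)\cdot W$ satisfies
\begin{equation}\label{rays}
 v\bigl(p+t(\pm\tau(p)-n(p))\bigr)=\mp c\,\kappa(p)\,t^2+O(t^3)
 \qquad\text{as }t\downarrow0.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from the last condition in \eqref{system}. Along
$\dO$ we have
\[
 v=f\,\tau\cdot\tau(p),\qquad
 \partial_nv=-\kappa f\,\tau\cdot\tau(p)+(n\cdot\partial_nW)\,n\cdot\tau(p).
\]
If $f$ and $\partial_sf$ vanish at $p$, these formulas give $v(p)=0$,
$\nabla v(p)=0$ and $\partial_s(\partial_nv)(p)=c\,\kappa(p)$. Let $S$ be the
Hessian of $v$ at $p$. Since $\nabla v(p)=0$, the last identity says that
$S(\tau,n)=c\,\kappa(p)$. As $A=I$ near $p$, we also have
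$\tr S=-\lambda v(p)=0$. Therefore
\[
 S(\pm\tau-n,\pm\tau-n)=\tr S\mp2S(\tau,n)=\mp2c\,\kappa(p),
\]
and \eqref{rays} is Taylor's formula.
\end{proof}

\subsection{Ground states with values in a half-plane}

\begin{proposition}\label{closed}
Let $W$ be a ground state with $e\cdot W\ge0$ in $\Omega$ for some unit vector
$e$. Then $f$ vanishes only at the two points where $n=\pm e$, and both zeros
are simple.
\end{proposition}

\begin{proof}
Choose coordinates with $e=(1,0)$. Parametrize $\dO$ by the normal angle
$\phi$, so that $n=(\cos\phi,\sin\phi)$ and $\tau=(-\sin\phi,\cos\phi)$. The
antipodal map is $\phi\mapsto\phi+\pi$. Let $a$ be the point with $\phi=0$.
On $\dO$,
\begin{equation}\label{bvalues}
 W_1=-f\sin\phi,\qquad W_2=f\cos\phi .
\end{equation}
Since $W_1\ge0$ and $f$ is continuous and odd,
\begin{equation}\label{signf}
 f\le0\quad\text{for }0\le\phi\le\pi,\qquad f(a)=f(-a)=0 .
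\end{equation}
If $W_1$ vanished identically, then $W=0$ on $\dO$ by \eqref{bvalues}, and
Lemma~\ref{maxp} would give $W\equiv0$. So $W_1>0$ in $\Omega$ by the strong
maximum principle. At any zero $p$ of $f$, Hopf's lemma gives
$\partial_nW_1(p)<0$. In terms of the constant $c$ of Lemma~\ref{saddle} and
the normal angle $\phi_p$ of $p$, this reads
\begin{equation}\label{hopf}
 c\cos\phi_p<0 .
\end{equation}

\smallskip
\emph{Step 1. The zeros at $\pm a$ are simple.}
Suppose that $\partial_sf(a)=0$. At $a$ we have $\tau(a)\cdot W=W_2$, and
$c<0$ by \eqref{hopf}. By \eqref{rays} there is $t_0\in(0,a_1)$ such that
\[
 \pm W_2\bigl(a+t(-1,\pm1)\bigr)>0\qquad\text{for }0<t\le t_0 .
\]
Lemma~\ref{maxp} provides paths $\gamma_\pm$ in $\{\pm W_2>0\}$ from
$a+t_0(-1,\pm1)$ to $\dO$. By \eqref{bvalues} and \eqref{signf}, $\gamma_-$
ends at $q_-$ or $-q_-$ for a point $q_-$ with $0<\phi<\pi/2$. Likewise,
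$\gamma_+$ ends at $q_+$ or $-q_+$ for a point $q_+$ with $\pi/2<\phi<\pi$.

Both paths avoid $\pm a$, and these are the only points of $\cO$ with
$|x_1|=a_1$. So both paths lie in $\{|x_1|<a_1-\varepsilon\}$ for some
$\varepsilon\in(0,t_0)$. Consider the symmetric convex domain
$\Omega'=\Omega\cap\{|x_1|<a_1-\varepsilon\}$. Prolong $\gamma_\pm$ along the
two rays to the points $p_\pm=a+\varepsilon(-1,\pm1)\in\partial\Omega'$.
Starting from $p_-$, one meets $p_-,p_+,q_-,q_+$ in this order on
$\partial\Omega'$ before reaching $-p_-$. By Lemma~\ref{cross}, $\gamma_-$
meets $\gamma_+\cup(-\gamma_+)$. But $W_2$ is even, negative on $\gamma_-$ and
positive on $\gamma_+$. This contradiction shows that
$\partial_sf(\pm a)\ne0$.

\smallskip
\emph{Step 2. A further zero separates a nodal set.}
Suppose that $f(p)=0$ with $0<\phi_p<\pi$. Then $\partial_sf(p)=0$ by
\eqref{signf}, while $c\ne0$ and $\phi_p\ne\pi/2$ by \eqref{hopf}. Reflecting
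the pair and the field in the $x_1$-axis preserves our hypotheses and replaces
$\phi_p$ by $\pi-\phi_p$ modulo $\pi$. So we may assume $0<\phi_p<\pi/2$.

Let $I_1,I_2,I_3$ be the symmetric subsets of $\dO$ on which $\phi$ lies,
modulo $\pi$, in
\[
 (0,\phi_p),\qquad(\phi_p,\phi_p+\pi/2),\qquad(\phi_p+\pi/2,\pi),
\]
respectively. Put $v=\tau(p)\cdot W$ and $w=n(p)\cdot W$. These functions are
even, and on $\dO$
\[
 v=f\cos(\phi-\phi_p),\qquad w=-f\sin(\phi-\phi_p).
\]
By \eqref{signf}, they have the following signs:
\begin{equation}\label{signs}
 \begin{aligned}
 &v\le0\ \text{ on }I_1\cup I_2,&\qquad&v\ge0\ \text{ on }I_3,\\
 &w\le0\ \text{ on }I_1,&&w\ge0\ \text{ on }I_2\cup I_3 .
 \end{aligned}
\end{equation}
Also $v=0$ at all endpoints of these arcs.

Since $c\ne0$, \eqref{rays} shows that $v>0$ on a short open segment issuing
from $p$. By Lemma~\ref{maxp} and \eqref{signs}, there is a path from $p$ to
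$I_3$ on which $v\ge0$. Lemma~\ref{cross} now shows that no path in
$\{x\in\cO:v(x)<0\}$ joins $I_1$ to $I_2$. Let $D$ be the union of those
components of $\{x\in\cO:v(x)<0\}$ that meet $I_1$. Then
\begin{equation}\label{D}
 D=-D,\qquad D\cap\dO=I_1\cap\{v<0\}.
\end{equation}

\smallskip
\emph{Step 3. The comparison field.}
Define
\begin{equation}\label{Y}
 Y=\one_D\,v\;\tau(p)+\one_{\{w<0\}}\,w\;n(p).
\end{equation}
This field is even and Lipschitz. By \eqref{signs} and \eqref{D},
\begin{equation}\label{Ytrace}
 Y=\one_{I_1}W\qquad\text{on }\dO ,
\end{equation}
so $Y\in X(\Omega)$. In the constant frame $\tau(p),n(p)$, the components of
$Y$ have gradients $\one_D\nabla v$ and $\one_{\{w<0\}}\nabla w$ almost
everywhere. Together with \eqref{Ytrace}, this gives $\E_A(Y)=\E_A(W,Y)$.
Similarly $\|Y\|^2=\int_\Omega W\cdot Y$. Hence \eqref{EL} yields
\[
 \E_A(Y)=\lambda\|Y\|^2 .
\]

By Step 1, $f<0$ when $\phi\in(0,\pi)$ is close to $0$ or to $\pi$. Thus $w$
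takes both signs on $\dO$, and therefore in $\Omega$. In particular $Y\ne0$,
so $Y$ is a ground state. Its component $n(p)\cdot Y=\min(w,0)$ is then a
smooth nonpositive solution of the equation in \eqref{system}. This solution
is not identically zero, yet it vanishes at interior points. That contradicts
the strong maximum principle, so the zero $p$ does not exist.
\end{proof}

\subsection{Deformation to the disk}

\begin{proof}[Proof of Theorem~\ref{two}]
Call a ground state \emph{regular} if it satisfies the conclusion of the
theorem. If $W$ is regular, label the zeros $\pm a$ of $f$ so that $f<0$ on
the open arc from $a$ to $-a$. On this arc $n(a)\cdot\tau<0$. So
$n(a)\cdot W\ge0$ on $\dO$, and then in $\Omega$ by Lemma~\ref{maxp}. With
Proposition~\ref{closed}, we obtain
\begin{equation}\label{equiv}
 W\text{ is regular}\quad\Longleftrightarrow\quad
 e\cdot W\ge0\text{ in }\Omega\text{ for some unit vector }e .
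\end{equation}

We join $(\Omega,A)$ to the unit disk by admissible pairs $(\Omega_t,A_t)$,
$0\le t\le1$. First interpolate linearly between $A$ and $I$. Then, keeping
$A_t=I$, interpolate linearly between the support function $h$ of $\Omega$ and
the constant $1$. The radius of curvature $h+h''$ stays positive.

Choose odd diffeomorphisms $\Psi_t:\cO\to\overline{\Omega_t}$ that depend
continuously on $t$ in $C^\infty$. The map
$Y\mapsto(D\Psi_t)^{-1}\,Y\circ\Psi_t$ identifies the even fields in
$X(\Omega_t)$ with those in $X(\Omega)$. After this identification, the
energies and the $L^2$ norms are forms on a fixed space, and their
coefficients depend continuously on $t$ in $C^\infty$. So the minimum
$\lambda_t$ is continuous in $t$, and the elliptic estimates for ground states
are uniform in $t$. It follows that
\[
 \mathcal M=\{(t,W):W\text{ is a ground state of }(\Omega_t,A_t),\
 \|W\|=1\}
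\]
is compact in $[0,1]\times C^1(\cO;\R^2)$.

Let $\mathcal R\subset\mathcal M$ consist of the pairs with $W$ regular.
Having exactly two zeros, both simple, is an open condition on $f$ in $C^1$,
so $\mathcal R$ is open. By \eqref{equiv} it is also closed. It is invariant
under $W\mapsto-W$, and each fiber of $\mathcal M$ over $[0,1]$ is connected
modulo this sign. Hence each fiber lies in $\mathcal R$ or in its complement.
The projections of $\mathcal R$ and $\mathcal M\setminus\mathcal R$ are
therefore disjoint compact sets that cover $[0,1]$, and one of them is empty.

At $t=1$, Lemma~\ref{hodge} shows that the ground states are the gradients of
the functions $C\,J_1(\sqrt\mu\,r)\cos(\theta-\theta_0)$, where $J_1$ is the
Bessel function. For these, $f$ is a nonzero multiple of
$\sin(\theta-\theta_0)$. So they are regular, and $\mathcal R=\mathcal M$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

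On the rectangle $(-\ell_1,\ell_1)\times(-\ell_2,\ell_2)$, every second
eigenfunction has the form
$\sum_{k=1}^2c_k\sin(\pi x_k/(2\ell_k))$, and \eqref{monotone} holds with $e$
parallel to $(c_1,c_2)$. Its level sets are graphs over open intervals of
$e^\perp$, by the argument in Section~\ref{sec:levels}. In the rest of this
section $\Omega$ is a bounded symmetric convex domain that is not a rectangle,
and $u\in\mathcal S$ is normalized by $\|\nabla u\|=1$.

\subsection{Selecting the eigenfunction}

For a smooth even field $B$ of symmetric matrices with compact support in
$\Omega$, put
\[
 \B(Y)=\sum_{k=1}^2\int_\Omega B\nabla Y_k\cdot\nabla Y_k .
\]

\begin{lemma}\label{select}
The field $B$ can be chosen so that the minimum of $\B$ on
$\{\nabla v:v\in\mathcal S,\ \|\nabla v\|=1\}$ is attained only at
$\pm\nabla u$.
\end{lemma}

\begin{proof}
If $\dim\mathcal S=1$, take $B=0$. Otherwise, by \eqref{odd}, there is
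$v\in\mathcal S$ such that $\nabla u,\nabla v$ is an orthonormal basis of
$\nabla\mathcal S$. Let $H$ and $K$ be the Hessians of $u$ and $v$. Then
\[
 \B(\cos\alpha\,\nabla u+\sin\alpha\,\nabla v)
 =C_B+\frac{\cos2\alpha}2\int_\Omega\tr\bigl(B(H^2-K^2)\bigr)
 +\frac{\sin2\alpha}2\int_\Omega\tr\bigl(B(HK+KH)\bigr),
\]
where $C_B$ does not depend on $\alpha$. The symmetric matrix fields
$H^2-K^2$ and $HK+KH$ are even. If they are linearly independent, we can
choose $B$ so that the first integral is $-1$ and the second is $0$, and the
lemma follows.

Suppose that they are linearly dependent. After a rotation of the basis, we
may assume $HK+KH\equiv0$. Work in a small disk on which $uv\ne0$, so that
$\tr H=-\mu u$ and $\tr K=-\mu v$ do not vanish. At a given point, choose an
orthonormal frame in which $H$ is diagonal, with entries $h_1,h_2$. The
relation becomes
\[
 (h_1+h_2)K_{12}=0,\qquad h_1K_{11}=h_2K_{22}=0 .
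\]
Hence $H$ and $K$ have rank one and orthogonal ranges. On the disk we may
therefore write
\[
 H=-\mu u\,\xi\otimes\xi,\qquad K=-\mu v\,\eta\otimes\eta,\qquad\eta=J\xi,
\]
with a smooth unit field $\xi$. The symmetry of the third derivatives of $u$
gives
\[
 -\mu u\,(\partial_\eta\xi)\cdot\eta
 =(\partial_\eta H)(\xi,\eta)=(\partial_\xi H)(\eta,\eta)=0 .
\]
Thus $\partial_\eta\xi=0$. The same argument for $v$ gives
$\partial_\xi\eta=0$, so $\xi$ and $\eta$ are constant. Since $H\eta=0$, the
function $\eta\cdot\nabla u$ is constant on the disk. It solves the eigenvalue
equation with $\mu>0$, so it vanishes on the disk, and by analyticity in
$\Omega$. This contradicts Lemma~\ref{rect}.
\end{proof}

\subsection{Monotonicity on convex domains}

\begin{proposition}\label{unimodal}
Let $f=\tau\cdot\nabla u$ on $\dO$. There is $a\in\dO$ such that $f\le0$
almost everywhere on the arc from $a$ to $-a$.
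\end{proposition}

\begin{proof}
By mollifying the support function of $\Omega$ and adding small constants, we
obtain smooth symmetric convex domains $\Omega_j\supset\Omega$ of positive
curvature that converge to $\Omega$ in the Hausdorff metric. Let $T_j$ be the
radial map, homogeneous of degree one, that sends $\dO$ onto
$\partial\Omega_j$. The maps $T_j:\cO\to\overline{\Omega_j}$ are uniformly
bi-Lipschitz and converge uniformly to the identity. We write $\E_j$ for the
energy $\E$ on $\Omega_j$.

\smallskip
\emph{Step 1. Compactness.}
Let $Y_j\in X(\Omega_j)$ satisfy $\|Y_j\|=1$ and $\E_j(Y_j)\le C$. We claim
that a subsequence converges weakly in $H^1(\Omega)$ to some $Y\in X(\Omega)$
with
\begin{equation}\label{compact}
 \|Y\|=1,\qquad\E(Y)\le\liminf_j\E_j(Y_j),\qquad
 Y_j\circ T_j\to Y\ \text{ in }L^2(\dO).
\end{equation}
By \eqref{gaffney}, the norms of $Y_j$ in $H^1(\Omega_j)$ are bounded. Along a
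subsequence, $Y_j$ and $Y_j\circ T_j$ converge weakly in $H^1(\Omega)$, and
they have the same limit $Y$ because $T_j$ tends to the identity. Compactness
of the trace map gives the last assertion of \eqref{compact}, and weak lower
semicontinuity gives the second. The Sobolev inequality for $Y_j\circ T_j$
bounds $Y_j$ in $L^4(\Omega_j)$. As $|\Omega_j\setminus\Omega|\to0$, we get
$\|Y\|=1$. Finally, for $\varphi\in C_c^\infty(\R^2)$ we may pass to the limit
in $\int_{\Omega_j}(Y_j\cdot\nabla\varphi+\varphi\diver Y_j)=0$. This shows
that $Y\cdot n=0$ on $\dO$.

\smallskip
\emph{Step 2. Test fields.}
Let $z_j\in H^2(\Omega_j)$ be the solution with mean zero of
\[
 -\Delta z_j=\mu u\one_\Omega\ \text{ in }\Omega_j,\qquad
 \partial_nz_j=0\ \text{ on }\partial\Omega_j .
\]
It is odd. So $Z_j=\nabla z_j$ is an even element of $X(\Omega_j)$, and
$\E_j(Z_j)=\mu^2\|u\|^2=\mu$. For $\varphi\in H^1(\Omega_j)$ we have
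$\int_{\Omega_j}Z_j\cdot\nabla\varphi=\int_\Omega\nabla u\cdot\nabla\varphi$.
Thus $Z_j$ is the orthogonal projection of $\one_\Omega\nabla u$ onto the
gradients in $L^2(\Omega_j)$. If $\widetilde u\in H^1(\R^2)$ extends $u$, then
\[
 \|Z_j-\one_\Omega\nabla u\|_{L^2(\Omega_j)}
 \le\|\nabla\widetilde u\|_{L^2(\Omega_j\setminus\Omega)}\longrightarrow0 .
\]
Hence $m_j:=\|Z_j\|^2\to1$. Choose $B$ as in Lemma~\ref{select} and extend it
by zero. Since $Z_j-\nabla u$ is harmonic in $\Omega$, we also have
$\B(Z_j)\to\B(\nabla u)$.

\smallskip
\emph{Step 3. Approximation of $\nabla u$ by ground states.}
Let $\nu_j$ be the minimum value $\lambda$ for the pair $(\Omega_j,I)$. Then
$\nu_j\le\mu/m_j$. Step 1 and Lemma~\ref{hodge} give $\liminf\nu_j\ge\mu$.
Therefore $\delta_j:=\mu/m_j-\nu_j$ is nonnegative and tends to zero. Put
\[
 \varepsilon_j=\sqrt{\delta_j}+1/j,\qquad A_j=I+\varepsilon_jB .
\]
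For large $j$ the pair $(\Omega_j,A_j)$ is admissible, and its energy is
$\E_j+\varepsilon_j\B$. Let $W_j$ be a ground state of this pair with
$\|W_j\|=1$. Comparison with $Z_j$ gives
\begin{equation}\label{sandwich}
 \nu_j+\varepsilon_j\B(W_j)\le\E_j(W_j)+\varepsilon_j\B(W_j)
 \le\frac{\mu+\varepsilon_j\B(Z_j)}{m_j}.
\end{equation}
By \eqref{gaffney}, $|\B(W_j)|\le C\E_j(W_j)$, so the second inequality yields
$\limsup\E_j(W_j)\le\mu$. By Step 1 and Lemma~\ref{hodge}, a subsequence of
$W_j$ converges to $\nabla v$ for some $v\in\mathcal S$ with
$\|\nabla v\|=1$. Interior estimates for the equations in \eqref{system} make
the convergence smooth on compact subsets of $\Omega$. The two outer terms of
\eqref{sandwich} now give
\[
 \B(\nabla v)=\lim_j\B(W_j)
 \le\lim_j\Bigl(\frac{\delta_j}{\varepsilon_j}+\frac{\B(Z_j)}{m_j}\Bigr)
 =\B(\nabla u).
\]
By Lemma~\ref{select}, $v=\pm u$. Changing the sign of $W_j$ if necessary, we
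may assume $v=u$.

\smallskip
\emph{Step 4. The sign of the boundary values.}
By Theorem~\ref{two}, there is $a_j\in\partial\Omega_j$ such that
$W_j\cdot\tau\le0$ on the arc from $a_j$ to $-a_j$, with the opposite sign on
the other arc. The first arc is $\partial\Omega_j\cap\{a_j\times x\ge0\}$. For
a tangent field $Y$ we have $x\times Y=(x\cdot n)(Y\cdot\tau)$ on the
boundary, and $x\cdot n>0$. Since $T_j$ is radial, it follows that
\[
 (a_j\times x)\,\bigl(x\times W_j(T_jx)\bigr)\le0\qquad\text{for }x\in\dO .
\]
Pass to a subsequence with $a_j\to a\in\dO$ and use \eqref{compact}. We obtain
$(a\times x)(x\cdot n)f\le0$ almost everywhere on $\dO$, which is the
assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, {\rm(i)} and {\rm(iii)}]
Let $a$ be given by Proposition~\ref{unimodal}, and let $e$ be the outward
unit normal of any supporting line at $a$. By convexity and symmetry,
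$e\cdot\tau\le0$ on the arc from $a$ to $-a$. So the even function
$w=e\cdot\nabla u\in H^1(\Omega)$ has trace $f\,(e\cdot\tau)\ge0$ on all of
$\dO$. Its negative part $w^-$ belongs to $H^1_0(\Omega)$, and testing
$-\Delta w=\mu w$ gives $\|\nabla w^-\|^2=\mu\|w^-\|^2$. Since
$\mu<\lambda_D$, we have $w\ge0$. By Lemma~\ref{rect}, $w\not\equiv0$. The
strong maximum principle now gives \eqref{monotone}.

If $\dO$ is smooth with positive curvature, then Lemma~\ref{hodge} and
\eqref{odd} show that $\nabla u$ is a ground state of $(\Omega,I)$. By
Theorem~\ref{two} it has exactly two zeros on $\dO$, and by \eqref{monotone}
it has none in $\Omega$. The boundary zeros are the points where $u$ attains
its maximum and minimum.
\end{proof}

\subsection{Uniqueness of the hot spot}

\begin{proof}[Proof of Theorem~\ref{main}, {\rm(ii)}]
Let $M=\max u>0$. By \eqref{monotone}, this value is attained only on $\dO$.
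By Proposition~\ref{unimodal} and \eqref{odd}, $u$ is monotone on the two arcs
joining $a$ to $-a$. So $\Gamma=\{u=M\}$ is a closed boundary arc containing
$a$, and $u=-M$ exactly on $-\Gamma$. In view of the preceding proof, it
remains to show that $\Gamma$ is a single point. Suppose that it is not. The
trace of $\nabla u$ vanishes on $\pm\Gamma$, so any point of $\Gamma$ can
serve as $a$ in Proposition~\ref{unimodal}.

\smallskip
\emph{Step 1. The arc $\Gamma$ contains no segment.}
Suppose that it contains a segment of the line $x_1=c$. The function
$u-M\cos(\sqrt\mu\,(x_1-c))$ and its gradient vanish on this segment. Its
extension by zero across the segment solves the eigenvalue equation, so it
vanishes identically by analyticity. This contradicts Lemma~\ref{rect}.

\smallskip
\emph{Step 2. The gradient near $\Gamma$.}
Let $p$ be a relative interior point of $\Gamma$ at which $\dO$ has a tangent
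line. We claim that
\begin{equation}\label{blowup}
 \nabla u\bigl(p-r\,n(p)\bigr)=\mu Mr\,n(p)+o(r)\qquad\text{as }r\downarrow0 .
\end{equation}
Set $g=M-u$ in $\Omega$ and $g=0$ outside. Near $p$ we have $g\in H^2$,
$g\ge0$ and $\Delta g=\mu u\one_\Omega$. Since $g(p)=0$, Harnack's inequality
with bounded right-hand side gives $g(x)\le C|x-p|^2$ near $p$. The functions
$g_r(y)=r^{-2}g(p+ry)$ are therefore precompact in $C^1_{\rm loc}(\R^2)$ as
$r\downarrow0$.

The rescaled domains converge to the half-plane $\Pi=\{y\cdot n(p)<0\}$. So
any limit $g_0$ vanishes outside $\Pi$ and satisfies
$\Delta g_0=\mu M\one_\Pi$. The difference between $g_0$ and
$\frac12\mu M(y\cdot n(p))^2\one_\Pi$ is harmonic in $\R^2$ and vanishes on a
half-plane, so it is zero. Convergence of $\nabla g_r$ at $y=-n(p)$ gives
\eqref{blowup}.

\smallskip
\emph{Step 3. Two paths that must cross.}
Take $a$ to be a relative interior point of $\Gamma$ with a tangent line, and
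choose coordinates with $n(a)=(1,0)$. By Step 1 there are relative interior
points $p_-$ and $p_+$ of $\Gamma$, just before and just after $a$, that have
tangent lines and satisfy $\pm n_2(p_\pm)>0$. Let $w=\partial_2u$. By
\eqref{blowup}, a short open segment of the inward normal at $p_\pm$ lies in a
component $D_\pm$ of $\{x\in\Omega:\pm w>0\}$.

The function $\one_{D_\pm}w$ belongs to $H^1(\Omega)$. It does not belong to
$H^1_0(\Omega)$, since otherwise its Rayleigh quotient would be
$\mu<\lambda_D$. The trace of an $H^1$ function is its limit along almost
every radius. Hence there is a set of boundary points of positive measure at
which $\pm f\tau_2>0$ and the radius ends inside $D_\pm$. These points can be
taken outside $\Gamma\cup(-\Gamma)$. Choose one for each sign, and let $q_\pm$
be either that point or its antipode, whichever lies on the arc from $a$ to
$-a$.

The product $f\tau_2$ is even and $f\le0$ on this arc. Thus
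$\tau_2(q_-)>0>\tau_2(q_+)$. Along the arc $\tau_2=n_1$ is nonincreasing, so
$q_-$ precedes $q_+$. Consequently, one meets $p_-,p_+,q_-,q_+$ in this order
before reaching $-p_-$. We have a path from $p_-$ to $q_-$ or $-q_-$ that
lies in $D_-$ apart from its endpoints. We also have a path from $p_+$ to
$q_+$ or $-q_+$ that lies in $D_+$ apart from its endpoints. As $w$ is even,
the first path meets neither the second nor its antipodal image. This
contradicts Lemma~\ref{cross}.
\end{proof}

\subsection{The level sets}\label{sec:levels}

\begin{proof}[Proof of Corollary~\ref{levels}]
There are a point $a\in\dO$ and a supporting normal $e$ at $a$ such that
\eqref{monotone} holds and $u$ is monotone on the two arcs joining $a$ to
$-a$. This is Theorem~\ref{main}, and on a rectangle it follows from the
explicit formula for $u$. Choose coordinates with $e=(1,0)$.

For $y$ in the open projection of $\Omega$ to the $x_2$-axis, let $\rho(y)$ be
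the value of $u$ at the right endpoint of the chord $\Omega\cap\{x_2=y\}$. The
value at the left endpoint is $-\rho(-y)$. The function $\rho$ is continuous,
nondecreasing for $y\le a_2$ and nonincreasing for $y\ge a_2$. By
\eqref{monotone}, the chord meets $\{u=t\}$ at most once, and it does so
exactly when $\rho(y)>t$ and $\rho(-y)>-t$. These conditions define an open
interval. By the implicit function theorem, the level set is an analytic graph
over this interval, with slope $-\partial_2u/\partial_1u$.

Now let $\Omega$ be strictly convex, and write $w_k=\partial_ku$. The closure
of the level set avoids $\pm a$. So it suffices to bound $|w_2|/w_1$ near each
point $p\in\dO\setminus\{\pm a\}$. By strict convexity, $|\tau_1|$ is bounded
below on a boundary neighborhood of $p$. On this neighborhood the traces
satisfy $|w_2|\le Lw_1$ for some $L$.

Choose a smooth function $\chi$ with $0\le\chi\le1$ that vanishes near $p$ and
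for which the trace of $\chi w_1$ is not zero. Let $h,k\in H^1(\Omega)$ solve
the equation $-\Delta v=\mu v$ with boundary values $(|w_2|-Lw_1)^+$ and
$\chi w_1$, respectively. Since $\mu<\lambda_D$, these solutions exist and the
maximum principle gives
\[
 h\ge0,\qquad|w_2|\le Lw_1+h,\qquad0<k\le w_1\qquad\text{in }\Omega .
\]
The functions $e^{\sqrt\mu\,x_3}h$ and $e^{\sqrt\mu\,x_3}k$ are nonnegative
and harmonic in the Lipschitz domain $\Omega\times(-1,1)$. Both vanish
continuously on the boundary near $(p,0)$, and the second is positive inside.
The boundary Harnack principle \cite{Anc} states that the ratio of two such
functions is bounded near that point. Hence $h\le Ck$, and so
$|w_2|\le(L+C)w_1$ near $p$.
\end{proof}

\noindent\textbf{AI disclosure:} This paper, including its proofs, was
written by an AI system (Claude).

\end{document}
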